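\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\coef}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On the number of toroidal $n$-queens configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

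\begin{abstract}
In 1918, P\'olya considered the $n$-queens problem on a chessboard whose opposite sides are identified, and showed that it has a solution exactly when $n$ is coprime to $6$. For such $n$, Bowtell and Keevash determined the number $T(n)$ of solutions up to a factor $e^{o(n)}$. We prove the asymptotic formula
\[
T(n)=\bigl(e^{-3/2}+O(1/n)\bigr)\,n^3\,n!^3/n^{2n}.
\]
We also show that any $cn$ non-attacking queens on such a board can be completed to a solution, where $c>0$ is an absolute constant. Both results follow from an asymptotic formula for the number of common transversals of any fixed number of mutually orthogonal Latin squares that satisfy a stability condition. The proof is analytic and uses no absorption.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{toroidal $n$-queens configuration} is a set of $n$ squares $(x,y)\in\Z_n^2$ on which each of the four functions $x$, $y$, $x+y$, and $x-y$ is injective. It is thus a solution of the classical $n$-queens problem that remains a solution when the diagonals are continued across the sides of the board. We write $T(n)$ for the number of toroidal configurations and $Q(n)$ for the number of classical ones. The history of both problems is described by Bell and Stevens \cite{BS} and by Bowtell and Keevash \cite{BK}.

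In 1918, P\'olya \cite{Po} proved that $T(n)$ is positive precisely when $\gcd(n,6)=1$. In 1994, Rivin, Vardi, and Zimmermann \cite{RVZ} conjectured that $\log T(n)$ has order $n\log n$ for these $n$. In 2017, Luria \cite{Lu17} used entropy to prove $T(n)\le((1+o(1))n/e^3)^n$. In 2021, Bowtell and Keevash \cite{BK} proved the matching lower bound by combining a random greedy process with randomized algebraic construction and iterative absorption. Their theorem determines $T(n)$ up to a factor $e^{o(n)}$, and to our knowledge it has remained the best estimate. Simkin \cite{Si} determined $Q(n)$ to the same accuracy, and Lee \cite{Le} recently studied random partial toroidal configurations.

Glock, Munh\'a Correia, and Sudakov \cite{GMS} showed that on a large classical board, any $n/60$ non-attacking queens can be completed to a full configuration. Nielsen \cite{Ni} showed that $1/60$ cannot be replaced by a constant larger than $0.216$. Dai and Kelly \cite{DK} used the rainbow matching lemma of \cite{GMS} to prove that reflecting $n$-queens configurations exist for all large $n$. This lemma needs slack, in the sense that each diagonal must have noticeably fewer usable squares than each row. On the torus there is no slack, since every diagonal must contain a queen.

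In this paper, we determine $T(n)$ up to a factor $1+O(1/n)$, and we prove a toroidal completion theorem with a linear number of prescribed queens. The natural setting for our method is a more general counting problem, which we describe next.

\subsection{A Related Problem on Latin Squares}

For odd $n$, the tables of $x+y$ and $x-y$ are orthogonal Latin squares, and $T(n)$ is the number of their common transversals. For a single Latin square, precise counts were obtained by Eberhard, Manners, and Mrazovi\'c using versions of the circle method. They showed in \cite{EMM1} that the table of $x+y$ has $(e^{-1/2}+o(1))\,n\,n!^2/n^n$ transversals when $n$ is odd, which solves the toroidal \emph{semiqueens} problem. They later treated the tables of all finite groups \cite{EMM2} and quasirandom Latin squares \cite{EMM3}.

A second Latin square brings a new difficulty. The identity
\begin{equation}\label{eq:quadratic}
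(x+y)^2+(x-y)^2=2x^2+2y^2,
\end{equation}
which underlies P\'olya's obstruction at the prime $3$, causes quadratic phases to contribute to the main term, and these are not controlled by ordinary Fourier analysis. With more Latin squares, phases of higher degree appear. We handle all of them at once, by means of a general inequality for the coefficients of polynomials.

\subsection{Algebraic Formulation}

Let $[k]=\{1,\dots,k\}$, and let $\T$ and $\DD$ denote the unit circle and the closed unit disc in $\C$. We write $\E_{v\in S}$ for the average over a finite set $S$, and we multiply vectors coordinatewise.

\begin{definition}\label{def:net}
Let $k\ge2$. A \emph{$k$-net of order $n$} is a set $\Omega$ of $n^2$ \emph{squares} with $k$ partitions $V_1,\dots,V_k$, called \emph{classes}, each into $n$ \emph{lines}, such that two lines from different classes share exactly one square. Let $V$ be the disjoint union of the classes, and let $\omega_i\in V_i$ be the line containing the square $\omega$.
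\begin{itemize}
\item A set $W\subseteq V$ is \emph{balanced of order $m$} if each $W_i=W\cap V_i$ has size $m$. Let $\Omega_W$ be the set of squares whose $k$ lines all belong to $W$. A \emph{transversal} of $W$ is a subset of $\Omega_W$ that meets every line of $W$ exactly once, and $\tau(W)$ is the number of transversals.
\item For $z\in\C^V$, put $z^\omega=\prod_{i}z_{\omega_i}$. Let $\Gamma$ be the group of all $q\in\T^V$ such that $q^\omega=1$ for every square $\omega$. Let $\Gamma_0$ consist of those $q\in\Gamma$ that are constant on each class.
\item A balanced set $W$ is \emph{admissible} if $\prod_{v\in W}q_v=1$ for every $q\in\Gamma$.
\item The \emph{entropy} $H(W)$ is the maximum of $-\sum_\omega\nu(\omega)\log\nu(\omega)$ over the probability distributions $\nu$ on $\Omega_W$ that give mass $1/m$ to every line of $W$. In particular, $H(V)=2\log n$.
\item Put $\dist(z,z')=\max_i(\E_{v\in V_i}|z_v-z'_v|^2)^{1/2}$ and $\df(z)=(\E_{\omega\in\Omega}|z^\omega-1|^2)^{1/2}$. The net is \emph{$A$-stable} if $\dist(z,\Gamma)\le A\df(z)$ for every $z\in\T^V$.
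\end{itemize}
\end{definition}

A $k$-net is the same thing as a system of $k-2$ mutually orthogonal Latin squares, and $\tau(V)$ counts their common transversals. Multiplying $q^\omega$ over a transversal shows that admissibility is necessary for $\tau(W)>0$. Stability says that an approximate solution of the equations $q^\omega=1$ lies near an exact one. We can now state our results.

\begin{theorem}\label{thm:queens}
For $n$ coprime to $6$,
\[
T(n)=\left(e^{-3/2}+O\!\left(\frac1n\right)\right)\frac{n^3\,n!^3}{n^{2n}}
=\left(1+O\!\left(\frac1n\right)\right)\left(\frac{2\pi}{e}\right)^{3/2}n^{9/2}\left(\frac{n}{e^3}\right)^n.
\]
Moreover, there is an absolute constant $c>0$ such that, for these $n$, every set of at most $cn$ non-attacking queens on the torus is contained in a toroidal $n$-queens configuration.
\end{theorem}

Two of the three factors of $n$ in $n^3$ come from the linear relations among $x,y,x+y,x-y$, and the third comes from \eqref{eq:quadratic}. For comparison, the value $T(31)=13404947681712$ recorded in \cite{OEIS} is about $1.06$ times the first main term. We deduce Theorem~\ref{thm:queens} from the following result. Throughout the paper, $\kappa=\binom{k-1}{2}$.

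\begin{theorem}\label{thm:nets}
For all $k\ge3$ and $A\ge1$, there is $c>0$ with the following property. Let $n$ be sufficiently large in terms of $k$ and $A$, and let $W$ be an admissible balanced set of order $m=n-r$ in an $A$-stable $k$-net of order $n$, where $r\le cn$. Then $\Gamma/\Gamma_0$ is finite and
\[
\tau(W)=\left(e^{-\kappa/2}+O_k\!\left(\frac{r+1}{n}\right)\right)|\Gamma/\Gamma_0|\,\frac{m!^{k-1}}{m^{km}}\,e^{mH(W)}>0.
\]
\end{theorem}

\begin{corollary}\label{cor:linear}
Let $k\ge3$, and suppose that $n$ has no prime factor smaller than $k$. Let $\psi_i(x,y)=a_ix+b_iy$, for $i\in[k]$, be linear forms over $\Z_n$ such that $a_ib_j-a_jb_i$ is a unit whenever $i\ne j$. Then the number of $n$-element subsets of $\Z_n^2$ on which every $\psi_i$ is injective is
\[
\bigl(e^{-\kappa/2}+O_k(1/n)\bigr)\,n^{\kappa}\,\frac{n!^{k-1}}{n^{(k-2)n}}.
\]
Moreover, for some $c_k>0$, every set of size at most $c_kn$ on which every $\psi_i$ is injective is contained in such a subset.
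\end{corollary}

For $k=3$, the formula in Corollary~\ref{cor:linear} is the semiqueens formula of \cite{EMM1}. Theorem~\ref{thm:nets} also recovers the asymptotic formula of \cite{EMM2}, and hence the Hall--Paige conjecture for large groups (see Remark~\ref{rem:groups}). No such formula holds for all nets, as Luria \cite{Lu26} constructed Latin squares of odd order with at most $((2/3+o(1))n/e^2)^n$ transversals.

Section~\ref{sect:coefficient} presents our main tool, the coefficient lemma. In Section~\ref{sect:nets}, we use it to prove Theorem~\ref{thm:nets}. In Section~\ref{sect:queens}, we show that the relevant nets are stable and deduce Corollary~\ref{cor:linear} and Theorem~\ref{thm:queens}. We have not tried to optimize the constant $c$ in Theorem~\ref{thm:queens}, and it would be interesting to know its best value.

\section{The Coefficient Lemma}\label{sect:coefficient}

For a polynomial $F\in\C[z_1,\dots,z_N]$, let $\coef{F}$ denote the coefficient of $z_1z_2\cdots z_N$. In a $k$-net of order $n$, the polynomial $F=(\E_\omega z^\omega)^n$ has $N=kn$ variables and satisfies $\coef F=n!\,\tau(V)/n^{2n}$. We expect this coefficient to be $e^{-N+o(N)}$, but Cauchy's estimate on $\DD^N$ bounds it only by $1$. Thus the Cauchy integral has exponential cancellation, and we cannot discard a region just because $F$ is exponentially small there.

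The next lemma recovers the missing factor $e^{-N}$. The function $\Psi$ in its statement measures how far $z$ is from $\DD^N$, as judged by a family $\cG$ of test vectors. The lemma is effective when $e^{o(N)}$ test vectors suffice to detect every $z$ at which $F$ is much larger than it is on $\DD^N$.

\begin{lemma}[Coefficient lemma]\label{lemma:coefficient}
Let $B,K\ge1$, and let $\cG\subseteq\C^N$ be a finite non-empty set of vectors whose entries have modulus at most $B$. Define
\[
\Psi(z)=\max_{g\in\cG}\sum_{v=1}^N\bigl(\re(g_vz_v)-|g_v|\bigr).
\]
Then every $F\in\C[z_1,\dots,z_N]$ satisfies
\[
|\coef F|\le\exp\left(-N+\frac NK+B(K+1)\sqrt{2N\log|\cG|}\right)\max_{|z_1|=\dots=|z_N|=K}|F(z)|\,e^{-\Psi(z)}.
\]
\end{lemma}

The lemma may be viewed as a counterpart of the entropy bound of \cite{Lu17} that allows complex coefficients. To prove it, we insert into the Cauchy integral free parameters that may depend on the earlier variables. We choose these parameters by the exponential weights rule from online learning, whose standard analysis \cite[Chapter~2]{CL} we repeat.

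\begin{proof}
If $f$ is a polynomial in one variable, $a\in\C$, and $\xi$ is uniform on the circle of radius $K$, then
\begin{equation}\label{eq:onevariable}
\E\bigl[(a+\xi^{-1})e^{-a\xi}f(\xi)\bigr]=af(0)+\bigl(f'(0)-af(0)\bigr)=f'(0).
\end{equation}
Let $z_1,\dots,z_N$ be independent and uniform on this circle, and let each $a_v$ be a continuous function of $z_1,\dots,z_{v-1}$. Since the right side of \eqref{eq:onevariable} does not depend on $a$, we may integrate out $z_N,z_{N-1},\dots,z_1$ in turn to obtain
\[
\coef F=\E\Bigl[F(z)\prod_{v=1}^N(a_v+z_v^{-1})e^{-a_vz_v}\Bigr].
\]
Put $\ell_v(a)=|a|-\re(az_v)$. As $|a+z_v^{-1}|\le|a|+1/K\le\exp(|a|+1/K-1)$, we have
\begin{equation}\label{eq:losses}
|\coef F|\le e^{-N+N/K}\,\E\Bigl[|F(z)|\exp\Bigl(\sum_v\ell_v(a_v)\Bigr)\Bigr].
\end{equation}

We now choose the $a_v$. Fix $\theta>0$, and for $0\le v\le N$ and $g\in\cG$ let
\[
p_v(g)=\exp\Bigl(-\theta\sum_{u\le v}\ell_u(g_u)\Bigr),\qquad S_v=\sum_{g\in\cG}p_v(g).
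\]
Let $a_v$ be the mean of $g_v$ under the distribution $p_{v-1}/S_{v-1}$, which depends only on $z_1,\dots,z_{v-1}$. The function $\ell_v$ is convex, and $|\ell_v(g_v)|\le b$, where $b=B(K+1)$. By Hoeffding's lemma and Jensen's inequality,
\[
S_v/S_{v-1}\le\exp\bigl(-\theta\ell_v(a_v)+\theta^2b^2/2\bigr).
\]
Since $S_0=|\cG|$ and $S_N\ge e^{\theta\Psi(z)}$, multiplying these inequalities gives
\[
\sum_v\ell_v(a_v)\le-\Psi(z)+\frac{\log|\cG|}{\theta}+\frac{\theta Nb^2}{2}
\]
for every $z$. Substituting this into \eqref{eq:losses} and taking the infimum over $\theta$ proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:nets}}\label{sect:nets}

In this section, $W$ is a balanced set of order $m=n-r$ in a $k$-net of order $n$, and
\[
\rho=(r+1)/m\ge1/m.
\]
We assume throughout that $\rho$ is sufficiently small in terms of $k$. Implied constants depend only on $k$, and so does the constant $C$, whose value may change from one occurrence to the next.

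We begin by weighting the squares so that all lines of $W$ have the same weight. When $W=V$, we take every $\lambda_v$ below to be $1$.

\begin{lemma}\label{lemma:weighting}
There are real numbers $\lambda_v=1+O(\rho)$, for $v\in W$, such that $\nu(\omega)=\lambda^\omega/m^2$ is a probability distribution on $\Omega_W$ giving mass $1/m$ to every line of $W$. Moreover, the product of $\nu(\omega)$ over any transversal of $W$ equals $e^{-mH(W)}$.
\end{lemma}

\begin{proof}
Let $b$ be a large constant depending on $k$. Let $\mathcal K$ be the set of $\lambda\in[1-b\rho,1+b\rho]^W$ that have mean $1$ on every $W_i$. For $\lambda\in\mathcal K$ and $v\in W_i$, put
\[
S_v=\frac1m\sum_{\omega\in v\cap\Omega_W}\ \prod_{i'\ne i}\lambda_{\omega_{i'}}.
\]
Extend $\lambda$ by $1$ outside $W$, and first sum over all $n$ squares of $v$. The terms linear in $\lambda-1$ cancel, because $v$ meets every line of every other class once, so the sum is $n(1+O(b^2\rho^2))$. At most $kr$ squares of $v$ lie outside $\Omega_W$, and hence $S_v=1+O(\rho+b^2\rho^2)$. Therefore, for large $b$ and small $\rho$, the continuous map that replaces $\lambda_v$ by $S_v^{-1}/\E_{u\in W_i}S_u^{-1}$ sends $\mathcal K$ into itself. By Brouwer's theorem, it has a fixed point.

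At the fixed point, $\lambda_vS_v$ is constant on each $W_i$. Averaging over $W_i$ shows that this constant is $a=m^{-2}\sum_{\omega\in\Omega_W}\lambda^\omega$ for every $i$. Since $a=1+O(\rho)$, replacing $\lambda$ by $a^{-1/k}\lambda$ proves the first assertion.

If $\nu'$ is any distribution on $\Omega_W$ giving mass $1/m$ to every line of $W$, then its entropy is at most
\[
-\sum_\omega\nu'(\omega)\log\nu(\omega)=2\log m-\frac1m\sum_{v\in W}\log\lambda_v,
\]
with equality for $\nu'=\nu$. Thus $e^{-mH(W)}=m^{-2m}\prod_v\lambda_v$, which is the product of $\nu$ over any transversal.
\end{proof}

For $z\in\C^W$, define
\[
\Lambda(z)=\sum_{\omega\in\Omega_W}\nu(\omega)z^\omega,\qquad M(z)=\prod_{i=1}^k\E_{v\in W_i}z_v,\qquad\Delta=\Lambda-M.
\]
By Lemma~\ref{lemma:weighting},
\begin{equation}\label{eq:count}
\coef{\Lambda^m}=m!\,\tau(W)\,e^{-mH(W)}.
\end{equation}
Near the all-ones vector, $\Lambda^m=(M+\Delta)^m$ is well approximated by the truncated expansion
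\[
F_\eps=\sum_{0\le j\le\eps m}\binom mjM^{m-j}\Delta^j.
\]
Since $\Lambda(qz)=\Lambda(z)$ for $q\in\Gamma$, the polynomial $F_\eps(qz)$ approximates $\Lambda(z)^m$ near $\bar q$ in the same way. It depends only on the coset of $q$ modulo $\Gamma_0$. These polynomials play the role of the major arcs. The first of the following lemmas evaluates their contribution, and the second shows that what remains is negligible.

\begin{lemma}\label{lemma:major}
There is $\eps_0=\eps_0(k)>0$ such that, if $\eps,\rho\in(0,\eps_0]$ and $n$ is sufficiently large in terms of $k$ and $\eps$, then
\[
\coef{F_\eps}=\bigl(e^{-\kappa/2}+O(\rho)\bigr)(m!/m^m)^k.
\]
\end{lemma}

\begin{lemma}\label{lemma:minor}
There are $\eps\in(0,\eps_0]$ and $\delta,\rho_0>0$, depending only on $k$ and $A$, with the following property. If the net is $A$-stable, $\rho\le\rho_0$, and $n$ is sufficiently large in terms of $k$ and $A$, then $\Gamma/\Gamma_0$ is finite, and the polynomial
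\[
R(z)=\Lambda(z)^m-\sum_{q\in\Gamma/\Gamma_0}F_\eps(qz)
\]
satisfies $|\coef R|\le e^{-\delta m/8}(m!/m^m)^k$.
\end{lemma}

\subsection{The Main Term}

Our proof of Lemma~\ref{lemma:major} follows the outline of the major and sparse minor arc estimates in \cite{EMM2,EMM3}: we expand the condition that points be distinct by inclusion--exclusion, and show that pairings dominate. We bound the other terms by exposing the points in a random order.

Let $X=W_1\times\dots\times W_k$, with the uniform distribution. Identify $\omega\in\Omega_W$ with $(\omega_1,\dots,\omega_k)\in X$, extend $\nu$ by zero, and put $D=m^k\nu-1$. Then $M(z)=\E_{x\in X}z^x$ and $\Delta(z)=\E_{x\in X}D(x)z^x$. For $I\subseteq[k]$, let $D_I$ be the conditional expectation of $D$ given the coordinates in $I$. We have the following properties.
\begin{enumerate}
\item[(D1)] If $|I|\le1$, then $D_I=0$.
\item[(D2)] If $|I|=2$, then $\E|D_I|$ and $\E D_I^2$ are $O(\rho)$.
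\item[(D3)] For every $I$, the conditional expectation of $|D_I|$ given any two coordinates is at most $3$.
\end{enumerate}
Indeed, (D1) holds because every line of $W$ has mass $1/m$. If $|I|=2$, then the coordinates in $I$ determine a square $\omega$. We have $D_I=\lambda^\omega-1=O(\rho)$ if $\omega\in\Omega_W$, and $D_I=-1$ otherwise. The latter occurs for at most $krm$ of the $m^2$ pairs, which gives (D2). Property (D3) follows from $|D|\le m^k\nu+1$ and $\nu\le2/m^2$ when $I=[k]$, and then for all $I$ by the triangle inequality.

Fix sets $I_1,\dots,I_j\subseteq[k]$, each of size at least $2$, and consider $x=(x^1,\dots,x^j)\in X^j$. Two distinct indices $t,t'\in[j]$ are \emph{neighbors} if $x^t$ and $x^{t'}$ agree in at least one coordinate, and \emph{twins} if they agree in at least two. We call $x$ \emph{linked} if for all $t\in[j]$ and $i\in I_t$ there is $t'\ne t$ with $x^{t'}_i=x^t_i$. We call $x$ \emph{connected} if the neighbor relation defines a connected graph on $[j]$. For an event $\mathcal E\subseteq X^j$, put
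\[
\mu(\mathcal E)=\E_{x\in X^j}\Bigl[\one_{\mathcal E}(x)\prod_{t=1}^j|D_{I_t}(x^t)|\Bigr].
\]

\begin{lemma}\label{lemma:linked}
Let $1\le j\le m$ and $\theta_j=\max\{j^{-1/2},(j/m)^{1/4},\rho^{1/3}\}$. Then
\begin{enumerate}
\item $\mu(\text{linked})\le(C\theta_j\,j/m)^j$, and
\item if $3\le j\le1/\rho$, then $\mu(\text{linked and connected})\le(Cj/m)^j\min\{(j\rho)^{j/(6k)},\ j!\,j\rho\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=m/j\ge1$, and fix a linear order on $[j]$. Let $s_t$ be the minimum of $2$ and the number of coordinates in which $x^t$ agrees with some earlier point. Put $\alpha_t=1/\rho$ if $|I_t|=2$ and $\alpha_t=1$ otherwise, and define
\[
w_t=\alpha_t+u\,\one\{s_t\ge1\}+u^2\,\one\{s_t=2\}+ju^2\,\one\{t\text{ has an earlier twin}\}.
\]
Note that $w_t\ge u^{s_t}$. Given the earlier points, the first event here is a union of at most $kj$ conditions that each fix one coordinate of $x^t$. The second and third are unions of at most $k^2j^2$ and $k^2j$ conditions, respectively, that each fix two coordinates. By (D2) and (D3), the conditional expectation of $|D_{I_t}(x^t)|w_t$ is at most $C$. Hence, for every order,
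\begin{equation}\label{eq:weights}
\E\prod_t|D_{I_t}(x^t)|\,w_t\le C^j.
\end{equation}
By the inequality of arithmetic and geometric means, \eqref{eq:weights} remains true if each $w_t$ is replaced by its geometric mean $\bar w_t$ over all $j!$ orders.

Now fix a linked $x$. Let $\bar s_t$ be the arithmetic mean of $s_t$ over all orders, so that $\bar w_t\ge u^{\bar s_t}$. Each $t$ falls into one of three cases.

\smallskip
\textbf{Case 1}: $t$ has a twin $t'$. In half of the orders $t'$ precedes $t$, so $\bar s_t\ge1$ and $\bar w_t\ge u\sqrt j$. If $t$ has a second neighbor $t''$, then in a further sixth of the orders the three indices appear as $t'',t,t'$, so $\bar s_t\ge7/6$.

\smallskip
\textbf{Case 2}: $t$ has no twin and $|I_t|\ge3$. Then $t$ has three distinct neighbors through three distinct coordinates. The number of them preceding $t$ is uniform on $\{0,1,2,3\}$, so $\bar s_t\ge5/4$.

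\smallskip
\textbf{Case 3}: $t$ has no twin and $|I_t|=2$. Then $t$ has two distinct neighbors through two distinct coordinates. The number of them preceding $t$ is uniform on $\{0,1,2\}$, so $\bar s_t\ge1$ and $\bar w_t\ge(\rho^{-1}\cdot u\cdot u^2)^{1/3}=u\rho^{-1/3}$.

\smallskip
In every case $\bar w_t\ge u/\theta_j\ge u$, and (1) follows from \eqref{eq:weights}.

For (2), suppose also that $x$ is connected and $3\le j\le1/\rho$. Call $t$ a \emph{leaf} if it has only one neighbor. That neighbor is then a twin of $t$ and is not a leaf. Two leaves with the same neighbor agree with it in disjoint sets of coordinates, so no index is adjacent to more than $k/2$ leaves. Thus there are at least $j/k$ non-leaves. Since $u\ge1/(j\rho)$, the three cases show that each non-leaf has $\bar w_t\ge u(j\rho)^{-1/6}$. This gives the first bound in (2).

For the second bound, it suffices to find one order, depending on $x$, in which $\prod_tw_t\ge u^j/(j\rho)$, since we can then sum \eqref{eq:weights} over all orders. Any order with $\sum_ts_t\ge j+1$ will do. If there is none, then, as every $\bar s_t\ge1$, we have $\sum_ts_t=j$ in every order and $\bar s_t=1$ for every $t$. A non-leaf must then fall into Case~3, and any order that begins with it has $\prod_tw_t\ge u^j/\rho$.
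\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:major}]
Let $\beta_0=1$, and for $j\ge1$ let
\[
\beta_j=\frac{m^j}{j!}\,\E_{x\in X^j}\Bigl[\prod_{t=1}^jD(x^t)\prod_{i=1}^k\one\{x^1_i,\dots,x^j_i\text{ are distinct}\}\Bigr].
\]
Any $m-j$ distinct variables from each class form a monomial whose coefficient in $M^{m-j}$ is $((m-j)!/m^{m-j})^k$. Writing $(m)_j=m!/(m-j)!$, we obtain
\begin{equation}\label{eq:series}
\frac{\coef{F_\eps}}{(m!/m^m)^k}=\sum_{0\le j\le\eps m}\left(\frac{m^j}{(m)_j}\right)^{k-1}\beta_j.
\end{equation}
The indicator that $y_1,\dots,y_j$ are distinct is the determinant of the matrix $(\one\{y_t=y_{t'}\})_{t,t'}$. Expanding $k$ such determinants gives
\begin{equation}\label{eq:permutations}
\beta_j=\frac{m^j}{j!}\sum_{\sigma_1,\dots,\sigma_k\in S_j}\E\Bigl[\prod_tD(x^t)\prod_i\sgn(\sigma_i)\,\one\{x_i^{\sigma_i(t)}=x_i^t\text{ for all }t\}\Bigr].
\end{equation}
In a given term, let $I_t=\{i:\sigma_i(t)\ne t\}$. The indicators depend on $x^t$ only through the coordinates in $I_t$, so we may replace $D(x^t)$ by $D_{I_t}(x^t)$. By (D1), the term vanishes unless every $I_t$ has size at least $2$, and in that case only linked $x$ contribute. Let $L=\lceil\log(1/\rho)\rceil$, and note that $L\le\log m+1\le\eps m$.

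We first bound the terms of \eqref{eq:series} with $j>L$. Group the terms of \eqref{eq:permutations} according to $(I_1,\dots,I_j)$, for which there are at most $2^{kj}$ choices. This fixes the set $U_i$ of points moved by each $\sigma_i$. The signs of the derangements of $d\ge1$ points sum to $(-1)^{d-1}(d-1)$. So, for fixed $x$, the sum over $\sigma_i$ has modulus $\prod(d-1)\le2^j$, where $d$ runs over the multiplicities of the values in $(x^t_i)_{t\in U_i}$. Lemma~\ref{lemma:linked}(1) now gives $|\beta_j|\le(C\theta_j)^j$. We have $m^j/(m)_j\le e^j$, and $\theta_j$ is uniformly small for $L<j\le\eps m$ if $\eps_0$ is small. Hence the $j$th term of \eqref{eq:series} has modulus at most $e^{-j}$ in this range, and these terms contribute $O(\rho)$ in total.

Next, let $\gamma_j$ be the part of \eqref{eq:permutations} in which $\sigma_1,\dots,\sigma_k$ generate a transitive group. Every expectation in \eqref{eq:permutations} factors over the orbits of the group generated, so the exponential formula gives the identity of formal power series
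\[
\sum_{j\ge0}\beta_jy^j=\exp\Bigl(\sum_{j\ge1}\gamma_jy^j\Bigr).
\]
We have $\gamma_1=0$ and
\[
\gamma_2=\frac{m^2}{2}\sum_{|I|\ge2}(-1)^{|I|}m^{-|I|}\,\E D_I^2.
\]
By (D2), the sets of size $2$ contribute $O(\rho)$. If $|I|\ge3$, then the coordinates in $I$ determine at most one square, so
\[
m^{-|I|}\,\E D_I^2=\sum_\omega\nu(\omega)^2-m^{-|I|}=(1+O(\rho))m^{-2}.
\]
Since $\sum_{|I|\ge3}(-1)^{|I|}=-\bigl(1-k+\binom k2\bigr)=-\kappa$, we find that $\gamma_2=-\kappa/2+O(\rho)$.

For $3\le j\le L$, only linked and connected $x$ contribute to $\gamma_j$, and there are at most $j!^k$ terms. The second bound in Lemma~\ref{lemma:linked}(2) gives $\gamma_j=O(\rho)$ for $3\le j\le12k$. Since $\rho$ is small, the first bound gives
\[
2^j|\gamma_j|\le\bigl(CL^{k+1}\rho^{1/(6k)}\bigr)^j\le\rho^{j/(12k)}\qquad\text{for }12k<j\le L.
\]
Therefore $\exp(\sum_{j\le L}\gamma_jy^j)=e^{-\kappa y^2/2}+O(\rho)$ for $|y|\le2$. Write $e^{-\kappa y^2/2}=\sum_jh_jy^j$. By Cauchy's estimate, $h_j=O(e^{-j})$ for all $j$, and $\beta_j=h_j+O(2^{-j}\rho)$ for $j\le L$. In this range we also have $(m^j/(m)_j)^{k-1}=1+O(j^2/m)$. The terms of \eqref{eq:series} with $j\le L$ thus sum to $\sum_{j\le L}h_j+O(\rho)=e^{-\kappa/2}+O(\rho)$.
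\end{proof}

\subsection{The Remainder}

We need two more lemmas before we prove Lemma~\ref{lemma:minor}. Let $\Lambda_V(y)=\E_{\omega\in\Omega}y^\omega$ and $M_V(y)=\prod_i\E_{v\in V_i}y_v$ be the polynomials $\Lambda$ and $M$ for the whole net. The exponent $3/2$ below is what makes the truncation in $F_\eps$ possible.

\begin{lemma}\label{lemma:cubic}
In every $k$-net with $k\ge2$, every $y\in\DD^V$ satisfies
\[
|\Lambda_V(y)-M_V(y)|\le C(1-|M_V(y)|)^{3/2}.
\]
Moreover, there is $c_0=c_0(k)>0$ such that every $q\in\Gamma\setminus\Gamma_0$ satisfies $|M_V(q)|\le1-kc_0$ and $\dist(q,\Gamma_0)\ge c_0$.
\end{lemma}

\begin{proof}
Let $t=1-|M_V(y)|$. On $V_i$, write $y=\mu_i+\xi_i$, where $\mu_i$ is the mean. Then $|\xi_i|\le2$ and $\E|\xi_i|^2\le1-|\mu_i|^2\le2t$. Expand $\Lambda_V(y)=\E_\omega\prod_i(\mu_i+\xi_i(\omega_i))$. The lines $\omega_1,\dots,\omega_k$ of a random square are uniform and pairwise independent, so the terms with one or two factors $\xi_i$ vanish. For distinct $a,b,c$, pairwise independence and the Cauchy--Schwarz inequality give $\E|\xi_a\xi_b\xi_c|\le\|\xi_a\xi_b\|_2\|\xi_c\|_2\le(2t)^{3/2}$. This proves the first assertion.

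For $y=q\in\Gamma$ we have $\Lambda_V(q)=1$, so $t\le Ct^{3/2}$. Thus either $t\ge C^{-2}$ or $t=0$, and in the latter case $q\in\Gamma_0$. Finally, $|M_V(q)-1|\le k\dist(q,\Gamma_0)$.
\end{proof}

We now construct the test vectors. For $i\in[k]$ and $y\in\DD^W$, define $\phi^{i,y}\in\DD^W$ to be zero outside $W_i$, with
\[
\phi^{i,y}_v=m\sum_{\omega\in v\cap\Omega_W}\nu(\omega)\prod_{i'\ne i}y_{\omega_{i'}}\qquad\text{for }v\in W_i.
\]
Let $\cD$ be the convex hull of these vectors. It is compact and invariant under multiplication by scalars in $\T$. Observe that
\begin{equation}\label{eq:dualq}
\phi^{i,\bar q}_v=q_v\qquad\text{for }q\in\Gamma\text{ and }v\in W_i.
\end{equation}
The next lemma says that the gradient of $\Lambda$ has low complexity, a notion that comes from the work of Chatterjee and Dembo \cite{CD} on large deviations. The proof is a sampling argument in the style of Maurey.

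\begin{lemma}\label{lemma:cover}
For every fixed $\zeta>0$, there is a set $\cD'\subseteq\cD$ of size $e^{o(n)}$ such that every element of $\cD$ is within $\ell^1$-distance $\zeta m$ of $\cD'$. Moreover, $|\Gamma/\Gamma_0|\le e^{o(n)}$. The $o(n)$ terms depend only on $k$ and $\zeta$.
\end{lemma}

\begin{proof}
Let $p=m^{-1/k}$, and fix $i$ and $y$. Choose independent random variables $\tilde y_v$ with mean $y_v$, each of which is zero with probability $1-p$ and otherwise is $2/p$ times a fourth root of unity. Define $\phi^{i,\tilde y}$ by the same formula, so that its mean is $\phi^{i,y}$. Distinct squares of a line $v$ have no other line in common, so the summands of $\phi_v^{i,\tilde y}$ are independent. Its variance is therefore at most $m(2/m)^2(4/p)^{k-1}=O(p)$.

By Markov's inequality, some outcome $\tilde y$ has at most $3kpm$ non-zero entries and satisfies $\|\phi^{i,\tilde y}-\phi^{i,y}\|_1=O(m\sqrt p)$. There are $\exp(O(pm\log m))=e^{o(n)}$ possible outcomes with so few non-zero entries. Hence the vectors $\phi^{i,y}$ are covered by $e^{o(n)}$ balls of radius $O(m\sqrt p)$.

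By sampling $\ell$ times independently from a convex combination, we see that every element of $\cD$ is within distance $km/\sqrt\ell$ of an average of $\ell$ vectors $\phi^{i,y}$. Taking $\ell$ to be a large constant, we cover $\cD$ by $e^{o(n)}$ balls of radius $\zeta m/2$. We obtain $\cD'$ by choosing a point of $\cD$ from each ball that meets it.

For the last assertion, apply the first with $W=V$ and $\zeta=c_0^2/8$. Assign to each $q\in\Gamma$ a $k$-tuple of points of $\cD'$ approximating $\phi^{1,\bar q},\dots,\phi^{k,\bar q}$. If $q$ and $q'$ receive the same tuple, then $\dist(q,q')^2\le4\zeta<c_0^2$ by \eqref{eq:dualq}, so they lie in the same coset by Lemma~\ref{lemma:cubic}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:minor}]
Choose $\eta>0$ small in terms of $k$, and put $\eps=\eta^{5/4}$. Then choose $\delta>0$ small in terms of $k$, $A$, and $\eta$, and choose $\rho_0$ small in terms of $k$ and $\delta$. Put
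\[
K=16k/\delta,\qquad\zeta=\delta/(4kK^{k-1}).
\]
Define a seminorm on $\C^W$ by $\|z\|=\max_{\phi\in\cD}m^{-1}\re\sum_v\phi_vz_v$. If $z$ and $y$ have entries of modulus at most $K$, then changing one class at a time and using \eqref{eq:dualq} shows that, for all $q\in\Gamma$,
\begin{equation}\label{eq:lipschitz}
|\Lambda(z)-\Lambda(y)|\le kK^{k-1}\|z-y\|\quad\text{and}\quad|M(qz)-M(qy)|\le kK^{k-1}\|z-y\|.
\end{equation}
By von Neumann's minimax theorem, used as in the proofs of the dense model theorem in \cite{Go,RTTV},
\begin{equation}\label{eq:minimax}
\min_{y\in\DD^W}\|z-y\|=\max_{\phi\in\cD}\frac1m\sum_{v\in W}\bigl(\re(\phi_vz_v)-|\phi_v|\bigr).
\end{equation}

Let $\cD'$ be given by Lemma~\ref{lemma:cover} with $\zeta/(2K+2)$ in place of $\zeta$. Choose a constant $B\ge1$ with $4K^ke^{-B\zeta/2}\le e^{-\delta/4}$, let $\cG=\{0\}\cup B\cD'$, and define $\Psi$ as in Lemma~\ref{lemma:coefficient}. Note that $\Psi\ge0$. We claim that
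\begin{equation}\label{eq:claim}
|R(z)|\,e^{-\Psi(z)}\le e^{-\delta m/4}\qquad\text{whenever }|z_v|=K\text{ for all }v\in W.
\end{equation}
Given this, Lemma~\ref{lemma:coefficient} with $N=km$ yields
\[
|\coef R|\le\exp\bigl(-km+\delta m/16+o(n)-\delta m/4\bigr)\le e^{-\delta m/8}e^{-km},
\]
which suffices because $m!/m^m\ge e^{-m}$. We prove \eqref{eq:claim} in two cases.

\smallskip
\textbf{Case 1}: $\|z-y\|>\zeta$ for all $y\in\DD^W$.

By \eqref{eq:minimax} and the choice of $\cD'$, some $\phi\in\cD'$ satisfies $\sum_v(\re(\phi_vz_v)-|\phi_v|)\ge\zeta m/2$. Hence $\Psi(z)\ge B\zeta m/2$. On the other hand, $|R(z)|\le(1+|\Gamma/\Gamma_0|)(3K^k)^m\le(4K^k)^m$. Now \eqref{eq:claim} follows from the choice of $B$.

\smallskip
\textbf{Case 2}: $\|z-y\|\le\zeta$ for some $y\in\DD^W$.

Extend $y$ by zero to $V$. Then $\Lambda_V(y)=\Lambda(y)+O(\rho)$ and $M_V(qy)=M(qy)+O(\rho)$. By \eqref{eq:lipschitz} and the choice of $\rho_0$, for all $q\in\Gamma$ we have
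\begin{equation}\label{eq:model}
|\Lambda(z)-\Lambda_V(y)|\le\delta/2\quad\text{and}\quad|M(qz)-M_V(qy)|\le\delta/2.
\end{equation}
Call the coset of $q$ \emph{near} if $|M_V(qy)|>1-\eta$, and \emph{far} otherwise.

For a far coset, \eqref{eq:model} gives $|M(qz)|\le1-\eta/2$ and $|\Delta(qz)|\le3$. As $\eps\log(3e/\eps)\le\eta/8$ for small $\eta$,
\begin{equation}\label{eq:far}
|F_\eps(qz)|\le(1-\eta/2)^{m/2}\sum_{j\le\eps m}\binom mj3^j\le e^{-\eta m/4}(3e/\eps)^{\eps m}\le e^{-\eta m/8}.
\end{equation}
For a near coset, Lemma~\ref{lemma:cubic} applied to $qy$, together with \eqref{eq:model}, gives $|\Delta(qz)|\le C\eta^{3/2}+\delta\le\eps/e^2$. Since $\Lambda(z)=M(qz)+\Delta(qz)$ and $|M(qz)|\le1+\delta/2$, we have
\begin{equation}\label{eq:near}
|\Lambda(z)^m-F_\eps(qz)|\le e^{\delta m/2}\sum_{j>\eps m}\left(\frac{em}{j}\cdot\frac{\eps}{e^2}\right)^j\le2e^{\delta m/2-\eps m}\le e^{-\delta m/2}.
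\end{equation}

At most one coset is near. Indeed, if the coset of $q$ is near, then for each $i$ there is $a_i\in\T$ with $\E_{v\in V_i}|y_v-a_i\bar q_v|^2\le2\eta$. If the same holds for $q'$, then the triangle inequality gives $|\E_{v\in V_i}q'_v\bar q_v|\ge1-4\eta$ for each $i$. Thus $|M_V(q'\bar q)|\ge1-4k\eta$, and $q'\bar q\in\Gamma_0$ by Lemma~\ref{lemma:cubic}.

If no coset is near, then $|\Lambda_V(y)|\le1-\delta$. This is the only place where we use stability. To see it, suppose that $|\Lambda_V(y)|>1-\delta$. Then $\E_{v\in V_i}|y_v|>1-\delta$ for each $i$, so there is $y'\in\T^V$ with $\E_{v\in V_i}|y_v-y'_v|<\delta$ for each $i$. It satisfies $|\Lambda_V(y')|>1-(k+1)\delta$. Multiplying $y$ and $y'$ on $V_1$ by a scalar in $\T$ does not change which cosets are near, so we may assume that $\Lambda_V(y')$ is positive. Then $\df(y')^2=2-2\Lambda_V(y')\le2(k+1)\delta$. By stability, some $q\in\Gamma$ has $\dist(y',\bar q)\le A\sqrt{2(k+1)\delta}$. Hence
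\[
|M_V(qy)-1|\le k\bigl(\delta+A\sqrt{2(k+1)\delta}\bigr)<\eta,
\]
and the coset of $q$ is near, a contradiction.

Thus either exactly one coset is near and \eqref{eq:near} applies, or all cosets are far and $|\Lambda(z)|^m\le e^{-\delta m/2}$ by \eqref{eq:model}. In both situations, \eqref{eq:far} and Lemma~\ref{lemma:cover} give
\[
|R(z)|\le e^{-\delta m/2}+e^{o(n)}e^{-\eta m/8}\le e^{-\delta m/4},
\]
which proves \eqref{eq:claim}.
\end{proof}

It remains only to add the main term and the remainder.

\begin{proof}[Proof of Theorem~\ref{thm:nets}]
Take $\eps$ and $\delta$ from Lemma~\ref{lemma:minor}. If $c$ is small and $n$ is large, then Lemmas~\ref{lemma:major} and~\ref{lemma:minor} both apply, and $e^{-\delta m/8}\le\rho$. Since $W$ is admissible, $\coef{F_\eps(qz)}=\coef{F_\eps}\prod_{v\in W}q_v=\coef{F_\eps}$ for every $q\in\Gamma$. Therefore
\[
\coef{\Lambda^m}=|\Gamma/\Gamma_0|\coef{F_\eps}+\coef R=\bigl(e^{-\kappa/2}+O(\rho)\bigr)|\Gamma/\Gamma_0|\,(m!/m^m)^k.
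\]
Together with \eqref{eq:count}, this gives the formula for $\tau(W)$, which is positive when $c$ is small enough.
\end{proof}

\section{Proof of Theorem~\ref{thm:queens}}\label{sect:queens}

To apply Theorem~\ref{thm:nets}, we must verify stability and compute $\Gamma/\Gamma_0$. We prove stability by adding one class at a time. The argument is similar in spirit to the proof of Eisner and Tao \cite{ET} that a bounded function with almost maximal Gowers norm is close to a polynomial phase.

\begin{lemma}\label{lemma:stable}
Every $2$-net is $2$-stable. Let $k\ge3$, and suppose that a finite group $G$ acts on the squares of a $k$-net, permutes the lines within each class, and has the lines of $V_k$ as its orbits. If the net formed by $V_1,\dots,V_{k-1}$ is $A$-stable, then the $k$-net is $A'$-stable, where $A'$ depends only on $k$ and $A$.
\end{lemma}

\begin{proof}
Let $z\in\T^V$ and $\delta=\df(z)$. Suppose first that $k=2$, and let $\mu_i$ be the mean of $z$ on $V_i$. Then $\delta^2=2-2\re(\mu_1\mu_2)\ge2-2|\mu_1|$. So on $V_1$ the vector $z$ is within $L^2$-distance $\delta$ of a constant $a\in\T$. By the triangle inequality, on $V_2$ it is within $2\delta$ of $\bar a$. This proves the first assertion.

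Now let $k\ge3$. In this proof, implied constants may depend on $A$. Since all distances are at most $2$, we may assume that $\delta$ is small. Let $V'=V\setminus V_k$, let $\Gamma'$ and $\Gamma_0'$ be the groups of the smaller net, and let $y$ be the restriction of $z$ to $V'$. For $g\in G$, write $(y\circ g)_v=y_{gv}$. The squares $\omega$ and $g\omega$ lie on the same line of $V_k$, so $((y\circ g)\bar y)^\omega=z^{g\omega}/z^\omega$. Thus $\df((y\circ g)\bar y)\le2\delta$ in the smaller net, and there is $q_g\in\Gamma'$ with
\begin{equation}\label{eq:qg}
\dist\bigl(q_g(y\circ g),\,y\bigr)\le2A\delta.
\end{equation}

The maps $w\mapsto q(w\circ g)$, for $q\in\Gamma'$ and $g\in G$, form a compact group of linear maps of $\C^{V'}$. They are unitary on each $\C^{V_i}$ and commute with multiplication by elements of $\Gamma'_0$. For such a map $U$, put $|U|=\dist(Uy,\Gamma_0'y)$. Then $|UU'|\le|U|+|U'|$ and $|U^{-1}|=|U|$. If $U$ is given by $(q,g)$, then $Uy$ is within distance $2A\delta$ of $q\bar q_gy$ by \eqref{eq:qg}. So Lemma~\ref{lemma:cubic}, applied to $q\bar q_g$ in the smaller net, shows that either $|U|\le2A\delta$ or $|U|\ge c_0-2A\delta>4A\delta$. It follows that
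\[
\mathcal S=\{U:|U|\le2A\delta\}
\]
is a closed subgroup. It contains the map given by $(q_g,g)$ for every $g\in G$.

Fix $i<k$, and give $\C^{V_i}$ the normalized inner product. Let $P$ be the orthogonal projection onto the span of the restriction of $y$. Every $U\in\mathcal S$ satisfies $\|UPU^{-1}-P\|=O(\delta)$ in operator norm. The average $\bar P$ of $UPU^{-1}$ over the Haar measure of $\mathcal S$ is therefore a Hermitian operator that commutes with $\mathcal S$ and satisfies $\|\bar P-P\|=O(\delta)$. Its largest eigenvalue is simple, and has a unit eigenvector within $O(\delta)$ of the restriction of $y$. This vector is an eigenvector of every element of $\mathcal S$.

Doing this for each $i<k$, we obtain $y'\in\C^{V'}$ with $\dist(y,y')=O(\delta)$ such that, on each class, $q_g(y'\circ g)$ equals $y'$ times a constant in $\T$. The group $G$ is transitive on each $V_i$ with $i<k$, because an orbit meets every line of $V_i$. Hence $|y'_v|$ is constant on each class, and so $y'\in\T^{V'}$.

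Put $Y(\omega)=\prod_{i<k}y'_{\omega_i}$. Since $q_g\in\Gamma'$, there are constants $\chi(g)$ with $Y(g\omega)=\chi(g)Y(\omega)$ for all $\omega$. The function $\omega\mapsto Y(\omega)z_{\omega_k}$ satisfies the same identity. It is also within $O(\delta)$ of the constant $1$ in $L^2(\Omega)$, so its mean is non-zero. Taking means shows that $\chi(g)=1$ for all $g$. Thus $Y$ is constant on each line of $V_k$. Extending $y'$ to $V_k$ by the values of $\bar Y$ gives an element of $\Gamma$ at distance $O(\delta)$ from $z$.
\end{proof}

\begin{remark}\label{rem:groups}
The multiplication table of a finite group $G$ is a $3$-net, to which Lemma~\ref{lemma:stable} applies with the action $(x,y)\mapsto(xg^{-1},gy)$. Up to constants, the solutions of $q_1(x)q_2(y)q_3(xy)=1$ are the triples $(\chi,\chi,\bar\chi)$ with $\chi\colon G\to\T$ a homomorphism. So $|\Gamma/\Gamma_0|=|G^{\mathrm{ab}}|$, and sets $X,Y,Z$ of $m$ rows, columns, and symbols are admissible exactly when $\prod X\prod Y=\prod Z$ in $G^{\mathrm{ab}}$. For $m=|G|$, Theorem~\ref{thm:nets} is the asymptotic formula of \cite{EMM2}. For large groups it also counts the transversals of every admissible triple with $m\ge(1-c)|G|$, which may be compared with the existence theorems of M\"uyesser and Pokrovskiy \cite{MP}.
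\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
The fibers of $\psi_1,\dots,\psi_k$ form a $k$-net on $\Z_n^2$, and the sets to be counted are the transversals of $V$. The group $\ker\psi_i$ acts by translation, with the lines of $V_i$ as its orbits. By Lemma~\ref{lemma:stable} and induction, the net is $A$-stable for some $A$ depending only on $k$.

For each prime $p$ dividing $n$, the plane $\Z_p^2$ has $p+1>k$ lines through the origin. By the Chinese remainder theorem, there is $w\in\Z_n^2$ such that every $\psi_i(w)$ is a unit. The multiples of $w$ form a transversal, so $V$ is admissible.

Next, we show that $|\Gamma/\Gamma_0|=n^\kappa$. Each coset has a unique representative that equals $1$ on the $k$ lines through the origin. In additive notation, we must therefore count the tuples of functions $P_i\colon\Z_n\to\mathbb R/\Z$ such that
\begin{equation}\label{eq:functional}
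P_i(0)=0\text{ for all }i\qquad\text{and}\qquad\sum_{i=1}^kP_i\circ\psi_i=0.
\end{equation}
Fix $i$. For each $i'\ne i$ in turn, take the difference of the last equation along a vector on which $\psi_{i'}$ is $0$ and $\psi_i$ is $1$. This shows that the $(k-1)$th difference of $P_i$ vanishes, so $P_i(x)=\sum_{d=1}^{k-2}\alpha_d\binom xd$ for $x\in\Z$, with $\alpha_d\in\mathbb R/\Z$. Comparing the coefficients of $\binom{x}{d-1}$ in $P_i(x+n)=P_i(x)$ gives
\[
n\alpha_d+\sum_{j=2}^{k-1-d}\binom nj\alpha_{d+j-1}=0.
\]
As $(k-2)!$ is coprime to $n$, each binomial coefficient here is divisible by $n$. Downward induction on $d$ gives $n\alpha_d=0$. Hence $P_i(x)=\frac1n\sum_{d=1}^{k-2}u_{i,d}x^d$ for some $u_{i,d}\in\Z_n$.

The differences of the numbers $0,1,\dots,k-2$ are units, so a polynomial over $\Z_n$ of degree at most $k-2$ in one or two variables is determined by its values. Thus the $u_{i,d}$ are unique, and \eqref{eq:functional} is equivalent to the formal identities $\sum_iu_{i,d}\psi_i^d=0$ for $1\le d\le k-2$. The coefficients of $\psi_1^d,\dots,\psi_{d+1}^d$ form a matrix of Vandermonde type, with determinant
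\[
\pm\prod_{j=0}^d\binom dj\prod_{1\le i<i'\le d+1}(a_ib_{i'}-a_{i'}b_i),
\]
which is a unit. So the identity of degree $d$ has exactly $n^{k-d-1}$ solutions. Since $\sum_{d=1}^{k-2}(k-d-1)=\kappa$, we have $|\Gamma/\Gamma_0|=n^\kappa$. Theorem~\ref{thm:nets} with $W=V$ now gives the formula.

Finally, consider $r\le c_kn$ squares, no two on a common line, and let $W$ be the set of lines containing none of them. Then $W$ is balanced of order $n-r$. It is admissible, because $V$ is admissible and $q^\omega=1$ for each of the $r$ squares and each $q\in\Gamma$. For large $n$, Theorem~\ref{thm:nets} provides a transversal of $W$, and this completes the given squares to a transversal of $V$. By decreasing $c_k$, we may assume that $r=0$ for the remaining values of $n$, where the multiples of $w$ provide a completion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:queens}]
Apply Corollary~\ref{cor:linear} with $k=4$ to the forms $x$, $y$, $x+y$, and $x-y$. Their pairwise determinants are $\pm1$ and $\pm2$, and an integer has no prime factor smaller than $4$ exactly when it is coprime to $6$. Since $\kappa=3$, we obtain the first formula for $T(n)$ and the statement about completions. The second formula follows from Stirling's approximation.
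\end{proof}

\end{document}
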